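\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\newcommand{\ka}{\mathbf{k}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Zz}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Noether's problem for infinitesimal group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

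\begin{document}

\begin{abstract}
We show that Noether's problem has a negative answer for finite connected group schemes over an algebraically closed field of any characteristic $p>0$. The counterexamples are nilpotent of height one, and their fields of invariants are not even separably unirational. There are such examples of order $p^6$ for $p\geqslant 5$ and of order $p^5$ for $p\geqslant 11$. We also characterize the group schemes of height one whose fields of invariants are separably unirational: they are those which act generically freely on every variety of dimension at least that of their Lie algebra.
\end{abstract}

\maketitle

\section{Introduction}\label{secintro}
In this paper we settle Noether's problem for infinitesimal group schemes. A reduction step adapts two lemmas which Beyarslan, Hoffmann, Kamensky and Kowalski \cite{BHKK} developed for the model theory of fields with free operators. We work over an algebraically closed field $\ka$ of characteristic $p>0$. We begin by recalling the problem. Let $G$ be an affine group scheme of finite type over $\ka$ and let $V$ be a generically free linear representation of $G$. Noether's problem asks whether the field of invariants $\ka(V)^G$ is rational (purely transcendental) over $\ka$. One may also ask for any of the following weaker properties:
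$$\text{stably rational}\ \Rightarrow\ \text{retract rational}\ \Rightarrow\ \text{separably unirational}.$$
The last one holds trivially if $G$ is smooth, since then $\ka(V)$ is separable over $\ka(V)^G$.

For ordinary finite groups the situation is well known. Saltman \cite{Sa} and Bogomolov \cite{Bo} found groups of order prime to $p$ for which retract rationality fails, whereas for $p$-groups the answer is positive by a theorem of Kuniyoshi \cite{Ku}. For finite \emph{connected} (that is, infinitesimal) group schemes, the results we know of are all positive. The closest one is due to Otabe \cite{Ot}, who proved retract rationality for several classes of them, including simple group schemes attached to certain generalized Witt algebras.

Our main result says that the answer is negative in general, and that even the weakest property above fails. By Corollary \ref{supermain}, for every $p$ there is a nilpotent group scheme $G$ of height one, defined over $\Ff_p$, such that for each generically free representation $V$:
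\begin{enumerate}
\item the field $\ka(V)^G$ is not separably unirational, hence it is neither retract rational nor stably rational;
\item every smooth model of $\ka(V)^G$ has a non-zero regular $3$-form.
\end{enumerate}
For $p\geqslant 5$, one can take the group scheme of order $p^6$ whose restricted Lie algebra has a basis $X_1,X_2,X_3,Z_{12},Z_{13},Z_{23}$, where the $Z_{ij}$ are central and
$$[X_i,X_j]=Z_{ij}\quad (i<j),\qquad X_i^{[p]}=0,\qquad Z_{ij}^{[p]}=Z_{ij}.$$

The link with \cite{BHKK} is as follows. An action of $G$ on a field is a $B$-operator for $B=\ka[G]$, and $G$ has height one exactly when the Frobenius kills the augmentation ideal of $B$, which is the central assumption of \cite{BHKK}. The key idea there is that, under this assumption, operators vanish on $p$-th powers and can be prolonged both over separable extensions and over $p$-th roots of constants. We use these two prolongations to turn a separable parametrization of $\ka(V)^G$ into a basis of rational vector fields on a projective space, with constant brackets and $p$-th powers. Then we show that for suitable $G$, a wedge product of some of the dual $1$-forms has no poles, which is impossible.

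The second step draws on other sources. Regular differential forms were used to disprove rationality in characteristic $p$ by Koll\'ar \cite{Ko} and Totaro \cite{To}. The description of torsors of height one by forms goes back to Cartier \cite{Ca} and Artin--Milne \cite{AM}. Our bound on poles (Lemma \ref{contract}) is of the kind which underlies Kato's Swan conductor \cite{Kato}. Our groups are modelled on the central extensions in \cite{Sa,Bo}.

We also obtain the following:
\begin{itemize}
\item for $n\geqslant 7$, $r\geqslant 3$ and $p>n+1$, a \emph{general} central extension of height one of $\alpha_p^n$ by $\mu_p^r$ is a counterexample;
\item for $p\geqslant 11$, there is a counterexample of order $p^5$;
\item these group schemes have no generically free rational action on $\Pp^d$, where $d=\dim\Lie(G)$.
\end{itemize}
The last item should be compared with the results of Brion \cite{Br} and Gouthier \cite{Go}. By these results, a commutative trigonalizable infinitesimal group scheme has a generically free rational action on a given variety if and only if this variety has dimension at least $d$. So their criterion fails already for nilpotent group schemes of class two.

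The plan of the paper is the following. Section \ref{secop} contains the prolongation results and the characterization of separable unirationality (Theorem \ref{criterion}). Section \ref{secpoles} contains the estimates on poles. In Section \ref{secmain}, we construct the counterexamples (Theorems \ref{mainthm} and \ref{five}, Corollary \ref{supermain}). In Section \ref{secend}, we point out the limits of the method.

\section{$\fg$-operators and their prolongations}\label{secop}
All fields are finitely generated over $\ka$, and varieties are integral. Since $\ka$ is perfect, every derivation of a field $E$ is $\ka$-linear, and the dimension $N$ of the $E$-vector space $\Der(E)$ equals the transcendence degree of $E$. We also have $[E:E^p]=p^N$. A field $K$ is \emph{separably unirational} if some separable (not necessarily algebraic) extension of $K$ is rational over $\ka$.

We fix a restricted Lie algebra $\fg$ with a basis $D_1,\ldots,D_d$. Let $G$ be the corresponding group scheme of height one, which has order $p^d$. We write $\fa$ for the Lie algebra of $\alpha_p$, so $\fa^e$ is abelian of dimension $e$ with the zero $p$-operation.

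\subsection{Basic definitions}
\begin{definition}
A \emph{$\fg$-field} is a field $E$ with a homomorphism of restricted Lie algebras $\fg\to\Der(E)$.
\begin{enumerate}
\item Its \emph{field of constants} $E^{\fg}$ is the common kernel of $D_1,\ldots,D_d$.
\item We call $E$ \emph{free} if $D_1,\ldots,D_d$ are $E$-linearly independent in $\Der(E)$.
\item We call the structure a \emph{$\fg$-frame} on $E$ if they form a basis of $\Der(E)$.
\end{enumerate}
\end{definition}
\begin{remark}
By \cite[II, \S7]{DG}, a $\fg$-field structure on $\ka(X)$ is the same as a rational action of $G$ on the variety $X$, and $\ka(X)^{\fg}=\ka(X)^G$. This action is generically free if and only if the $\fg$-field is free. Generically free representations exist: embed $G$ in $\GL_N$ and let it act on $N\times N$ matrices by multiplication. Then the field of invariants is the function field of $\GL_N/G$.
\end{remark}
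If $E$ is a $\fg$-field, then $E^p\subseteq E^{\fg}$, and the $E$-span of $\fg$ in $\Der(E)$ is closed under brackets and $p$-th powers. So Jacobson's Galois correspondence \cite[Chapter IV, \S8]{Ja} gives the following.
\begin{fact}\label{jac}
If $E$ is a free $\fg$-field and $K=E^{\fg}$, then $[E:K]=p^d$ and $D_1,\ldots,D_d$ is an $E$-basis of $\Der_K(E)$.
\end{fact}
We will use three results of Cartier (see \cite{Ca}, \cite[Theorem 5.1]{Ka1} and \cite[Section 7.1]{Ka2}).
\begin{fact}\label{cartier}
Let $L$ be a field and let $C$ be the Cartier operator, which takes closed $1$-forms of $L$ to $1$-forms.
\begin{enumerate}
\item A closed form $\theta$ is exact if and only if $C\theta=0$.
\item For every closed $\theta$ and every $D\in\Der(L)$, we have
$$\big((C\theta)(D)\big)^p=\theta(D^p)-D^{p-1}\big(\theta(D)\big).$$
\item A finite-dimensional $L$-vector space with an integrable connection of $p$-curvature zero has a basis of horizontal vectors.
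\end{enumerate}
\end{fact}
\begin{example}\label{ex}
We give two frames on rational fields.
\begin{enumerate}
\item Let $H$ be a smooth connected linear algebraic group. Then $\ka(H)$ is rational, and the invariant vector fields form a $\Lie(H)$-frame on it.
\item On $\ka(x,y,u)$, consider the derivations
$$X_1=\partial_x-y^px^{p-2}\partial_y+yu\partial_u,\qquad X_2=-\partial_y,\qquad Z=u\partial_u.$$
We have $[X_1,X_2]=Z$, $Z^p=Z$, $X_2^p=0$, and $Z$ commutes with $X_1,X_2$. Moreover $X_1^p=0$, since $X_1^p$ kills $x$ and $y$, and $X_1^p(u)=(y^p+X_1^{p-1}y)u=0$. So this is a frame for a central extension of $\alpha_p^2$ by $\mu_p$.
\end{enumerate}
\end{example}

\subsection{Prolonging to a frame}
The next two statements adapt \cite[Lemmas 2.7 and 2.9]{BHKK} to our setting. We give proofs, since here the relations of $\fg$ have to be preserved.
\begin{lemma}\label{basechange}
Let $E$ be a free $\fg$-field with constants $K$. Let $K\subseteq K'$ be an extension such that $E':=E\otimes_KK'$ is a field. Then $E'$ is a free $\fg$-field with constants $K'$. The assumption holds whenever $K'$ is separable over $K$.
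\end{lemma}
\begin{proof}
We let $D_i$ act as $D_i\otimes 1$, which preserves all the relations. Kernels of $K$-linear maps commute with extension of scalars, so the constants are $K'$. There are $x_1,\ldots,x_d\in E$ with $\det(D_ix_j)\neq 0$, so $E'$ is free. Finally, $E\subseteq K^{1/p}$, and a separable extension of $K$ is linearly disjoint from $K^{1/p}$ over $K$.
\end{proof}
\begin{prop}\label{prolong}
Let $E$ be a free $\fg$-field of transcendence degree $d+e$ with constants $K$. Then the action of $\fg$ extends to a $(\fg\oplus\fa^e)$-frame on $K^{1/p}$.
\end{prop}
\begin{proof}
By Fact \ref{jac}, $[K:E^p]=p^e$. We choose $y_1,\ldots,y_e\in K$ with $K=E^p(y_1,\ldots,y_e)$, and we set $z_i:=y_i^{1/p}$ and $K':=K(z_1,\ldots,z_e)$. Then $K^{1/p}=E(z_1,\ldots,z_e)$ has degree $p^e$ over $E$. Hence
$$K'\cong K[T_1,\ldots,T_e]/(T_1^p-y_1,\ldots,T_e^p-y_e),\qquad K^{1/p}=E\otimes_KK'.$$
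We let $\fg$ act on the first factor, as in Lemma \ref{basechange}. We let $\fa^e$ act on the second factor by the $K$-derivations $\partial/\partial z_i$, which commute and have zero $p$-th powers. The two actions commute. Evaluating first at $z_1,\ldots,z_e$ and then on $E$, we see that these $d+e$ derivations are linearly independent. So they form a basis of $\Der(K^{1/p})$.
\end{proof}

\subsection{Fields of invariants}
We can now express separable unirationality in terms of operators.
\begin{theorem}\label{criterion}
For a generically free representation $V$ of $G$, the following are equivalent.
\begin{enumerate}
\item The field $\ka(V)^G$ is separably unirational.
\item There is a free $\fg$-field whose field of constants is rational.
\item There is a $\fg$-frame on $\ka(t_1,\ldots,t_d)$.
\item Every variety of dimension at least $d$ has a generically free rational action of $G$.
\end{enumerate}
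\end{theorem}
\begin{proof}
$(1)\Rightarrow(2)$. This follows from Lemma \ref{basechange}.

$(2)\Rightarrow(3)$. Let $E$ be free with constants $K=\ka(\Aa^N)$. By Fact \ref{jac}, $E=K(x_1,\ldots,x_d)$, where the elements $a_i:=x_i^p$ are $p$-independent in $K$ and $\det(D_ix_j)\neq 0$. In particular, $\dd a_1\wedge\ldots\wedge\dd a_d\neq 0$ in $\Omega^d_K$. We choose a non-empty affine open $W\subseteq\Aa^N$, with coordinate ring $R$, so small that:
\begin{itemize}
\item each $a_i$ lies in $R$, and $\dd a_1\wedge\ldots\wedge\dd a_d$ vanishes nowhere on $W$;
\item each $D_ix_j$ lies in $S:=R[x_1,\ldots,x_d]$, and $\det(D_ix_j)$ is a unit of $S$.
\end{itemize}
Then $\fg$ acts $R$-linearly on $S$. Take an affine subspace $\Lambda\subseteq\Aa^N$ of dimension $d$ which meets $W$ and on which the above $d$-form does not vanish identically. The restrictions of the $a_i$ form a $p$-basis of $\ka(\Lambda)$, so $S\otimes_R\ka(\Lambda)=\ka(\Lambda)^{1/p}$. This is a rational field of transcendence degree $d$, and the induced action of $\fg$ on it is free.

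$(3)\Leftrightarrow(4)$. Only one implication needs an argument. A field $E$ of transcendence degree $N\geqslant d$ is finite and separable over some $\ka(t_1,\ldots,t_N)$. We extend the given frame by letting it kill $t_{d+1},\ldots,t_N$. Each derivation then extends uniquely to $E$, and by uniqueness the relations of $\fg$ persist.

$(3)\Rightarrow(1)$. Let $F=\ka(t_1,\ldots,t_d)$ carry a frame, so $F^{\fg}=F^p$. Put $E:=\ka(V)$ and $K:=E^{\fg}$. Let $M$ be the field of fractions of $F\otimes_{\ka}E$ with the diagonal action of $\fg$, which is free.

Since $\Der(F)=F\otimes_{\ka}\fg$, the action of $\fg$ on $F\otimes_{\ka}V^*$ defines a connection. Its curvature and $p$-curvature vanish on a basis of $\Der(F)$, so they are zero. By Fact \ref{cartier}(3), the space $F\otimes_{\ka}V^*$ has an $F$-basis $u$ consisting of constants. Then $M=F(u)$ and $F^p(u)\subseteq M^{\fg}$. Comparing degrees, we get $M^{\fg}=F^p(u)$, which is rational over $\ka$.

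By \cite[Corollary 4.5]{BHKK}, in any extension of fields with derivations, the smaller field is linearly disjoint from the constants of the larger one over its own constants. As $[E:K]=p^d=[M:M^{\fg}]$, we obtain $M=E\otimes_KM^{\fg}$. Since $M$ is purely transcendental over $E$, the ring $M\otimes_E\overline{K}=M^{\fg}\otimes_K\overline{K}$ is reduced. Hence $M^{\fg}$ is separable over $K$.
\end{proof}
\begin{remark}\label{retract}
A field $K$ is \emph{retract rational} if there are a variety $X$ with $\ka(X)=K$, an open $U\subseteq\Aa^N$, and morphisms $X\to U\to X$ whose composition is the identity. We may shrink $X$ and $U$ so that $X$ is smooth. Then $U\to X$ has a surjective differential along the section, so it is dominant and separable. Thus retract rational fields are separably unirational.
\end{remark}

\section{Poles of differential forms}\label{secpoles}
Let $Y$ be a smooth variety of dimension $N$ with function field $L$. We fix a prime divisor on $Y$, with local ring $\OO$, valuation $v$ and residue field $\kappa$. We choose a uniformizer $t_1$, and units $t_2,\ldots,t_N\in\OO$ whose residues form a $p$-basis of $\kappa$. Then $\dd t_1,\ldots,\dd t_N$ is an $\OO$-basis of $\Omega^1_{\OO}$, and $t_1,\ldots,t_N$ is a $p$-basis of $L$. We set $\Delta_i:=t_i\,\partial/\partial t_i$.
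\begin{definition}
For $f\in L$, we put $\delta(f):=-v(f)\in\Zz\cup\{-\infty\}$. For $\theta\in\Omega^r_L$, we let $\delta(\theta)$ be the maximum of $\delta$ on the coefficients of $\theta$ in the basis
$$\frac{\dd t_{i_1}}{t_{i_1}}\wedge\ldots\wedge\frac{\dd t_{i_r}}{t_{i_r}}\qquad (i_1<\ldots<i_r).$$
\end{definition}
So $\delta$ is the order of the pole, measured against logarithmic forms. Clearly, we have $\delta(\theta+\theta')\leqslant\max(\delta(\theta),\delta(\theta'))$ and $\delta(\theta\wedge\theta')\leqslant\delta(\theta)+\delta(\theta')$.
\begin{lemma}\label{poles}
The following hold.
\begin{enumerate}
\item For every form $\theta$, we have $\delta(\dd\theta)\leqslant\delta(\theta)$.
\item Every exact $1$-form can be written as $\dd f$ with $\delta(f)=\delta(\dd f)$.
\item For every closed $1$-form $\theta$, we have $\delta(C\theta)\leqslant\delta(\theta)/p$.
\item If $\theta\in\Omega^r_L$ and $\delta(\theta)<0$, then $\theta\in\Omega^r_{\OO}$.
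\item For any $1$-forms $\alpha,\beta,\gamma$, we have
$$\delta(\alpha)+\delta(\alpha\wedge\beta\wedge\gamma)\leqslant\delta(\alpha\wedge\beta)+\delta(\alpha\wedge\gamma).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Each $f\in L$ is uniquely a sum $\sum_{\nu}c_{\nu}^pt^{\nu}$ over $\nu\in\{0,\ldots,p-1\}^N$, and
$$\delta(f)=\max_{\nu}\delta(c_{\nu}^pt^{\nu}).$$
Indeed, non-zero terms with different $\nu_1$ have different valuations modulo $p$. Leading parts of terms with the same $\nu_1$ cannot cancel, since the residues of $t_2,\ldots,t_N$ are $p$-independent.

The operator $\Delta_i$ multiplies the term with index $\nu$ by $\nu_i$. Hence it does not increase $\delta$, which gives $(1)$. For $(2)$, we subtract from a primitive its term $c_0^p$, which does not change the differential. Each remaining term survives in some $\Delta_if$, so $\delta(f)=\max_i\delta(\Delta_if)=\delta(\dd f)$.

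Since $\Delta_i^p=\Delta_i$, Fact \ref{cartier}(2) gives $((C\theta)(\Delta_i))^p=\theta(\Delta_i)-\Delta_i^{p-1}(\theta(\Delta_i))$, and $(3)$ follows. In $(4)$, all the coefficients are divisible by $t_1$, which cancels the only possible pole.

For $(5)$, choose $i$ with $\delta(\alpha(\Delta_i))=\delta(\alpha)$, and let $\iota$ be the contraction with $\Delta_i$. It does not increase $\delta$, and we have $(\alpha\wedge\beta)\wedge\iota(\alpha\wedge\gamma)=\alpha(\Delta_i)\,\alpha\wedge\beta\wedge\gamma$.
\end{proof}
The next lemma is where the toral elements of $\fg$ will be used.
\begin{lemma}\label{contract}
Let $m\geqslant 1$ and let $\eta,\beta$ be $1$-forms. Put $\theta:=\eta+\beta$. Assume that $\theta,C\theta,\ldots,C^{m-1}\theta$ are closed and that $C^m\theta=\eta$. Then
$$\delta(\dd\eta)\leqslant\delta(\eta)\leqslant\frac{\max(\delta(\beta),0)}{p^m}.$$
\end{lemma}
\begin{proof}
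The first inequality is Lemma \ref{poles}(1). By Lemma \ref{poles}(3), we have
$$p^m\delta(\eta)\leqslant\delta(\theta)\leqslant\max(\delta(\eta),\delta(\beta)).$$
If $\delta(\eta)>0$, then $p^m\delta(\eta)>\delta(\eta)$, so $p^m\delta(\eta)\leqslant\delta(\beta)$. Otherwise there is nothing to show.
\end{proof}

\section{Non-rational fields of invariants}\label{secmain}
Suppose that a field $L$ carries a frame. We identify the basis of the Lie algebra with a basis of $\Der(L)$, and we consider the dual basis of $\Omega^1_L$. A form $\omega$ from the dual basis takes values in $\ka$ on the Lie algebra. So for $D,D'$ in the Lie algebra, we have
\begin{equation}\label{mc}
\dd\omega(D,D')=-\omega([D,D']).
\end{equation}
The $p$-operations below are specified on a basis. This defines a restricted Lie algebra as soon as $(\ad D)^p=\ad(D^{[p]})$ for each basis element $D$, by \cite[Chapter V, Theorem 11]{Ja2}. In our cases both sides are zero.

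\subsection{Stable systems of alternating forms}
Let $n\geqslant 3$, and let $b=(b^1,\ldots,b^r)$ be a tuple of alternating bilinear forms on $\ka^n$, with matrices $(b^l_{ij})$. Let $q=p^m$, where $m\geqslant 1$.
\begin{definition}
\begin{enumerate}
\item The restricted Lie algebra $\fg(b,q)$ has a basis consisting of $X_1,\ldots,X_n$ and of central elements $Z_{l,s}$ (for $1\leqslant l\leqslant r$ and $s\in\Zz/m\Zz$), with
$$[X_i,X_j]=\sum_{l}b^l_{ij}Z_{l,0},\qquad X_i^{[p]}=0,\qquad Z_{l,s}^{[p]}=Z_{l,s+1}.$$
\item We call $b$ \emph{stable} if $b(A,A')\neq 0$ for all subspaces $0\neq A\subseteq A'\subseteq\ka^n$ with $\dim A+\dim A'=n$.
\end{enumerate}
\end{definition}
The group scheme of $\fg(b,q)$ is a central extension of $\alpha_p^n$ by $\mu_p^{rm}$, and it has order $p^nq^r$. The condition in $(2)$ is modelled on Wall's stability criterion for nets of quadrics \cite{Wa}, but we will not need geometric invariant theory. The pairs $(A,A')$ violating it form a closed subset of a union of flag varieties. As $\ka$ is algebraically closed, stability is therefore preserved by any extension of the ground field.
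\begin{example}\label{stableex}
Stable systems are abundant.
\begin{enumerate}
\item The cross product on $\ka^3$ is stable (here $n=r=3$), since it does not vanish on any pair of independent vectors.
\item For $n\geqslant 7$ and $r\geqslant 3$, a general $b$ is stable. To see this, let $a=\dim A\leqslant n/2$ and $w:=2n-3a$, so $w\geqslant 4$. The pairs $(A,A')$ form a variety of dimension $aw$. For a fixed pair, the equation $b(A,A')=0$ imposes
$$r\left(\binom{a}{2}+a(n-2a)\right)=\frac{ra(w-1)}{2}>aw$$
independent linear conditions on $b$.
\end{enumerate}
\end{example}
\begin{theorem}\label{mainthm}
Assume that $b$ is stable and $q>n+1$. Let $Y$ be a smooth variety such that $\ka(Y)$ carries a $(\fg(b,q)\oplus\fa^e)$-frame for some $e\geqslant 0$. Then $H^0(Y,\Omega^n_Y)\neq 0$.
\end{theorem}
\begin{proof}
Let $L=\ka(Y)$. In the basis of $\Omega^1_L$ dual to the frame, let $\omega_i$ correspond to $X_i$ and let $\eta_{l,s}$ correspond to $Z_{l,s}$. The form
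$$\Phi:=\omega_1\wedge\ldots\wedge\omega_n$$
is non-zero. Since $Y$ is smooth, it suffices to show that $\Phi$ is regular at the generic point of every prime divisor. We fix such a divisor and use the notation of Section \ref{secpoles}.

\smallskip\noindent
\emph{Step 1: the structure equations.} By \eqref{mc}, the forms $\omega_i$ and the forms $\eta_{l,s}$ with $s\neq 0$ are closed, and
\begin{equation}\label{deta}
\dd\eta_{l,0}=-\sum_{i<j}b^l_{ij}\,\omega_i\wedge\omega_j.
\end{equation}
Applying Fact \ref{cartier}(2) to each basis element of the frame, we get
$$C\omega_i=0,\qquad C\eta_{l,s}=\eta_{l,s-1}\quad(s\neq 0).$$
By Fact \ref{cartier}(1) and Lemma \ref{poles}(2), we can write $\omega_i=\dd f_i$ with $\delta(f_i)=\delta(\omega_i)$. We put
$$\beta_l:=\sum_{i<j}b^l_{ij}\,f_i\,\dd f_j,\qquad \theta_l:=\eta_{l,0}+\beta_l.$$
By \eqref{deta}, $\theta_l$ is closed. We have $\theta_l(X_j)=\sum_{i<j}b^l_{ij}f_i$, and $X_j$ kills this function, because $X_jf_i=0$ for $i\neq j$. On the other basis elements, $\theta_l$ takes the same constant values as $\eta_{l,0}$. Hence, for every basis element $D$, Fact \ref{cartier}(2) gives
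$$\big((C\theta_l)(D)\big)^p=\theta_l(D^p)=\eta_{l,0}(D^p).$$
This means that $C\theta_l=\eta_{l,-1}$. So $\theta_l,C\theta_l,\ldots,C^{m-1}\theta_l$ are closed and $C^m\theta_l=\eta_{l,0}$.

Let $\sigma:=\max_i\delta(\omega_i)$. If $\sigma\leqslant 0$, then all $f_i$ lie in $\OO$, so $\Phi=\dd f_1\wedge\ldots\wedge\dd f_n$ is regular. Assume now that $\sigma>0$. Since $\delta(\beta_l)\leqslant 2\sigma$, Lemma \ref{contract} yields
\begin{equation}\label{small}
\delta(\dd\eta_{l,0})\leqslant 2\sigma/q\qquad(1\leqslant l\leqslant r).
\end{equation}

\smallskip\noindent
\emph{Step 2: elementary divisors.} Let $T$ be the $\OO$-span of $\Delta_1,\ldots,\Delta_N$. The map $\omega=(\omega_1,\ldots,\omega_n):\Der(L)\to L^n$ is onto, so $\omega(T)$ is a lattice in $L^n$. Hence there are a basis $v_1,\ldots,v_n$ of $\OO^n$ and integers $\sigma_1\geqslant\ldots\geqslant\sigma_n$ such that
$$\omega(T)=\OO\,t_1^{-\sigma_1}v_1\oplus\ldots\oplus\OO\,t_1^{-\sigma_n}v_n.$$
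Looking at the entries and at the maximal minors of the matrix $(\omega_i(\Delta_j))$, we get
$$\sigma=\sigma_1,\qquad\delta(\Phi)=\sigma_1+\ldots+\sigma_n.$$
By \eqref{deta}, we have $b^l(\omega(D),\omega(D'))=-\dd\eta_{l,0}(D,D')$ for all $D,D'\in T$. Thus \eqref{small} gives
$$\sigma_i+\sigma_j+\delta\big(b^l(v_i,v_j)\big)\leqslant 2\sigma/q$$
for all $i,j,l$. Let $\bar v_1,\ldots,\bar v_n$ be the reduced basis of $\kappa^n$. We have shown that
\begin{equation}\label{support}
b(\bar v_i,\bar v_j)\neq 0\quad\Longrightarrow\quad\sigma_i+\sigma_j\leqslant 2\sigma/q.
\end{equation}

\smallskip\noindent
\emph{Step 3: stability.} Let $1\leqslant i\leqslant n/2$. We apply stability over $\kappa$ to the span $A$ of $\bar v_1,\ldots,\bar v_i$ and the span $A'$ of $\bar v_1,\ldots,\bar v_{n-i}$. We obtain $i'\leqslant i$ and $j'\leqslant n-i$ with $b(\bar v_{i'},\bar v_{j'})\neq 0$. By \eqref{support},
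$$\sigma_i+\sigma_{n-i}\leqslant\sigma_{i'}+\sigma_{j'}\leqslant 2\sigma/q.$$
By symmetry, $\sigma_i+\sigma_{n-i}\leqslant 2\sigma/q$ holds for all $1\leqslant i\leqslant n-1$. Summing over $i$, we get $\sigma_1+\ldots+\sigma_{n-1}\leqslant(n-1)\sigma/q$. The case $i=1$ also gives $\sigma_n\leqslant\sigma_{n-1}\leqslant 2\sigma/q-\sigma$. Therefore
$$\delta(\Phi)\leqslant\left(\frac{n+1}{q}-1\right)\sigma<0,$$
and $\Phi$ is regular by Lemma \ref{poles}(4).
\end{proof}

\subsection{An example of order $p^5$}
Assume in this subsection that $p\geqslant 11$. Let $\fg_5$ have a basis $X_1,X_2,X_3,Z_1,Z_2$, where $Z_1,Z_2$ are central and
$$[X_1,X_2]=X_3,\quad [X_1,X_3]=Z_1,\quad [X_2,X_3]=Z_2,\quad X_i^{[p]}=0,\quad Z_l^{[p]}=Z_l.$$
\begin{theorem}\label{five}
Let $Y$ be a smooth variety such that $\ka(Y)$ carries a $(\fg_5\oplus\fa^e)$-frame for some $e\geqslant 0$. Then $H^0(Y,\Omega^3_Y)\neq 0$.
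\end{theorem}
\begin{proof}
Let $\omega_i,\eta_l$ be the forms dual to $X_i,Z_l$. We fix a prime divisor and show that $\Phi:=\omega_1\wedge\omega_2\wedge\omega_3$ is regular along it. By \eqref{mc}, $\omega_1$ and $\omega_2$ are closed, and
$$\dd\omega_3=-\omega_1\wedge\omega_2,\qquad \dd\eta_l=-\omega_l\wedge\omega_3\quad(l=1,2).$$
As in Step 1 above, $\omega_1=\dd f_1$ and $\omega_2=\dd f_2$. The form $\omega_3+f_1\dd f_2$ is closed. Its only non-constant value on the basis is $f_1$, taken at $X_2$, and $X_2f_1=0$. It also vanishes on the $p$-th powers of the basis elements. By Fact \ref{cartier}, it equals $\dd f_3$ for some $f_3$. We choose $f_1,f_2$ and then $f_3$ so that $\delta(f_i)=\delta(\dd f_i)$. We put
$$\beta_1:=f_1\dd f_3-\tfrac12f_1^2\dd f_2,\qquad\beta_2:=f_2\dd f_3.$$
Then $\dd\beta_l=\omega_l\wedge\omega_3$, so $\eta_l+\beta_l$ is closed. The non-zero values of $\beta_1,\beta_2$ on the basis are
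$$\beta_1(X_2)=\tfrac12f_1^2,\quad\beta_1(X_3)=f_1,\quad\beta_2(X_2)=f_1f_2,\quad\beta_2(X_3)=f_2.$$
Hence $D^2(\beta_l(D))=0$ and $\beta_l(D^p)=0$ for each basis element $D$. Fact \ref{cartier}(2) now gives $C(\eta_l+\beta_l)=\eta_l$.

Let $a:=\max(\delta(\omega_1),\delta(\omega_2))$ and $c:=\delta(\omega_3)$. Then $\delta(f_3)\leqslant\max(c,2a)$. If $a\leqslant 0$ and $c\leqslant 0$, then all $f_i$ lie in $\OO$, and $\Phi=\dd f_1\wedge\dd f_2\wedge\dd f_3$ is regular. So we assume that $\max(a,c)>0$, and we set $M:=\max(0,a+c,3a)$. We have $\delta(\beta_l)\leqslant M$, so Lemmas \ref{contract} and \ref{poles}(1) give
$$\delta(\omega_l\wedge\omega_3)\leqslant M/p\quad(l=1,2),\qquad\delta(\omega_1\wedge\omega_2)\leqslant c.$$
We apply Lemma \ref{poles}(5) twice: first with $\alpha=\omega_3$, and then with $\alpha\in\{\omega_1,\omega_2\}$ such that $\delta(\alpha)=a$. We obtain
$$\delta(\Phi)\leqslant 2M/p-c,\qquad\delta(\Phi)\leqslant c+M/p-a.$$
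If $c\geqslant 2a$, then $c>0$ and $M\leqslant 3c/2$, so the first inequality gives $\delta(\Phi)\leqslant(3/p-1)c<0$. If $c<2a$, then $a>0$ and $M=3a$, so the sum of the two inequalities gives $2\delta(\Phi)\leqslant(9/p-1)a<0$. In both cases, $\Phi$ is regular by Lemma \ref{poles}(4).
\end{proof}

\subsection{Noether's problem}
We can now put the two halves of the argument together.
\begin{cor}\label{supermain}
Assume that either $\fg=\fg(b,q)$ with $b$ stable and $q>n+1$, or $\fg=\fg_5$ with $p\geqslant 11$ (in which case we set $n:=3$). Let $G$ be the corresponding group scheme. Let $X$ be any variety with a generically free rational action of $G$, for example a generically free representation, and let $K:=\ka(X)^G$.
\begin{enumerate}
\item If $Y$ is a smooth variety and $\ka(Y)$ is a separable extension of $K$, then $H^0(Y,\Omega^n_Y)\neq 0$.
\item The field $K$ is not separably unirational. Hence it is neither retract rational nor stably rational.
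\item There is no generically free rational action of $G$ on $\Pp^d$, where $d=\dim\fg$.
\end{enumerate}
In particular, Noether's problem has a negative answer for a nilpotent group scheme of height one, defined over $\Ff_p$, of the following order:
$$2^{12}\ \ (p=2),\qquad 3^9\ \ (p=3),\qquad p^6\ \ (p\geqslant 5),\qquad p^5\ \ (p\geqslant 11).$$
\end{cor}
\begin{proof}
For $(1)$, let $K':=\ka(Y)$. By Lemma \ref{basechange}, $K'$ is the field of constants of a free $\fg$-field. By Proposition \ref{prolong}, the field $L:=(K')^{1/p}$ carries a $(\fg\oplus\fa^e)$-frame for some $e$.

The $p$-th power map is a ring isomorphism $L\to K'$ which restricts to an automorphism of $\ka$. Twisting the structure morphism of $Y$ by this automorphism, we get a smooth variety $Y'$ with $\ka(Y')=L$. The schemes $Y$ and $Y'$ are the same. Since $\ka$ is perfect, differentials over $\ka$ coincide with differentials over $\Ff_p$, so $H^0(Y,\Omega^n_Y)\cong H^0(Y',\Omega^n_{Y'})$ as groups. The latter is non-zero by Theorem \ref{mainthm} or Theorem \ref{five}.

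Item $(2)$ follows from $(1)$ and Remark \ref{retract}, because $H^0(\Pp^N,\Omega^n)=0$. Item $(3)$ follows from $(2)$ and Theorem \ref{criterion}.

For the last assertion, let $b$ be the cross product, and let $q=8$ for $p=2$, $q=9$ for $p=3$, and $q=p$ for $p\geqslant 5$. Then $q>4$ and the order is $p^3q^3$. The order $p^5$ comes from $\fg_5$.
\end{proof}
\begin{remark}
Every central extension of height one of $\alpha_p^n$ by $\mu_p^r$ has its Lie algebra of the form $\fg(b,p)$. Indeed, the $p$-operation is bijective on $\Lie(\mu_p^r)$, so a basis of $\fa^n$ can be lifted to elements with zero $p$-th powers. By Example \ref{stableex}(2), if $n\geqslant 7$, $r\geqslant 3$ and $p>n+1$, then Corollary \ref{supermain} applies to a general such extension.
\end{remark}

\section{Limits of the method and open questions}\label{secend}

\subsection{Frobenius kernels}
By Example \ref{ex}(1) and Theorem \ref{criterion}, the first Frobenius kernel of a smooth linear algebraic group has separably unirational fields of invariants. So none of our examples is such a kernel. We do not know whether there is a group scheme of height one whose fields of invariants are separably unirational but not retract rational.

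\subsection{Unstable systems}
Some assumption on $b$ is needed in Theorem \ref{mainthm}, as Example \ref{ex}(2) shows (after adding a factor $\alpha_p$, to have $n=3$). On the other hand, stability is not necessary for Corollary \ref{supermain}(2). For instance, a free $(\fg\oplus\fa)$-field $E$ with constants $K$ contains the free $\fg$-field $E^{\fa}$ with the same constants, so $G\times\alpha_p$ is a counterexample whenever $G$ is one of our groups. We have no description of all $b$ for which the conditions of Theorem \ref{criterion} hold.

\subsection{Small and simple group schemes}
Over the complex numbers and for an odd prime $\ell$, the smallest $\ell$-groups with non-rational fields of invariants have order $\ell^5$ (see \cite{CK,HKK}). We have not shown that $p^5$ is the smallest possible order in the infinitesimal case. Our examples are nilpotent, so the problem remains open for the class of simple infinitesimal group schemes, some of which are treated in \cite{Ot}.

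\end{document}
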